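\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{te}{Theorem}
\newtheorem{p}[te]{Proposition}
\newtheorem{lemma}[te]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[te]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\db}{\bar\partial}
\newcommand{\oO}{\overline{\Omega}}
\newcommand{\oS}{\overline{S}}
\newcommand{\tR}{\tilde{R}}
\newcommand{\tS}{\tilde{S}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}

\title[Global irregularity without analytic discs]{Integral fluxes and global irregularity of the $\db$-Neumann problem on domains without analytic discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

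\begin{abstract}
We construct a smooth bounded pseudoconvex domain in $\C^2$ whose boundary contains no analytic disc and whose $\db$-Neumann problem is not globally regular. Its Bergman projection maps some function smooth up to the boundary outside the Sobolev space $W^2$. We first give a criterion for irregularity near a complex curve in the boundary, based on a normal operator which is a magnetic Laplacian on the curve. We then destroy all discs by small magnetic fields. An integrality condition on their fluxes allows us to meet the criterion, with the same exponent, at every stage of the construction.
\end{abstract}
\maketitle

\section*{Introduction}

Global regularity of the $\db$-Neumann problem can fail on a smooth bounded pseudoconvex domain. Christ \cite{Ch} proved this for the worm domains of Diederich and Forn{\ae}ss \cite{DF}, where the cause is a complex annulus in the boundary. Our aim is to produce the same failure when the boundary contains no complex curve at all.

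For such a domain $\Omega$, let $P$ be the orthogonal projection of $L^2(\Omega)$ onto the holomorphic functions, and let $N$ be the $\db$-Neumann operator on $(0,1)$-forms. \emph{Global regularity} means that $N$ preserves smoothness up to the boundary. An \emph{analytic disc} is a non-constant holomorphic map from the unit disc. Whether the absence of analytic discs from $\partial\Omega$ implies global regularity in $\C^2$ is stated as an open problem in Straube's survey \cite[Remark 2.7]{St}. The answer is negative.

\begin{te}\label{th1}
There is a bounded pseudoconvex domain $\Omega\subset\C^2$ with $C^\infty$ boundary such that
\begin{itemize}
\item $\partial\Omega$ contains no analytic disc;
\item $Pf\notin W^2(\Omega)$ for some $f\in C^\infty(\oO)$.
\end{itemize}
In particular, the $\db$-Neumann problem on $\Omega$ is not globally regular.
\end{te}

The last assertion follows from Kohn's formula $P=1-\db^*N\db$.

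We obtain $\Omega$ as a limit of domains which do have complex curves in their boundaries. Fix an integer $b\geq2$, and set
\[\gamma=\frac{\log b}{2\pi},\qquad \chi(s)=e^{-1/s}\ \text{ for } s>0,\qquad\chi(s)=0\ \text{ for }s\leq0.\]
Let $R$ be a smooth complex curve in $\C^*\times\C$ on which the first coordinate $z$ is locally injective. Let $S\Subset R$ be a smoothly bounded domain with defining function $d$. Near $\oS$ we use the coordinates $(x,\omega)\mapsto(z(x),w(x)+\omega)$, where $x\in R$, and we consider the inequality
\begin{equation}\label{model}
\re\big(\omega e^{-i\gamma\log|z|}\big)+\varepsilon\chi(d(x))<0,\qquad\varepsilon>0.
\end{equation}
The simplest case is an annulus $S\subset\{w=0\}$, which gives a flattened worm. In general, let $\tS=\{(x,\zeta)\in S\times\C:e^\zeta=z(x)\}$, with deck transformation $T(x,\zeta)=(x,\zeta+2\pi i)$. Let $G$ be the Dirichlet Green function of $\tS$, taken to be zero between different components.

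\begin{te}\label{th2}
Let $\Omega\subset\C^2$ be a smooth bounded pseudoconvex domain given by \eqref{model} near $\oS$. Assume that for some $y_0\in\tS$ and some integer $k\geq1$,
\begin{equation}\label{green}
\limsup_{j\to\infty}G(y_0,T^jy_0)^{1/j}>b^{-k}.
\end{equation}
Then $Pf\notin W^k(\Omega)$ for some $f\in C^\infty(\oO)$.
\end{te}

No symmetry of $S$ is needed, and nothing further is assumed about the rest of the boundary. By Harnack's inequality, \eqref{green} holds for some $k$ whenever $d\arg z$ has non-zero cohomology class on $S$. The role of this class in regularity theory was found by Boas and Straube \cite{BS}.

The closest earlier result to Theorem \ref{th1} is due to Matheos \cite{Ma}. He constructed a smooth pseudoconvex Hartogs domain in $\C^2$, without discs in the boundary, on which $N$ is not compact. Compactness implies global regularity \cite{KN}, so our conclusion is stronger. In the opposite direction, Wang, Yuan and Zhang \cite{WYZ} recently showed that in $\C^3$ a disc need not prevent compactness. As far as we know, all earlier smooth bounded pseudoconvex domains with irregular Bergman projection have complex curves in the boundary.

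Theorem \ref{th2} builds on the Fourier analysis of worm-like domains by Kiselman \cite{Ki} and Barrett \cite{Ba1,Ba2}. It also uses Christ's idea of working outside a discrete set of exponents. It does not contain Christ's theorem, since the usual worm is not Levi-flat near its annulus.

Our method comes from the work of Gol\'enia and Moroianu \cite{GM} on manifolds with cusps. They reduce a magnetic Laplacian to its normal operator on the cross-section of the end, and use exponential weights to avoid the parameters where this operator is not invertible. They find that an arbitrarily small field can remove the essential spectrum, whereas an \emph{integral} flux leaves it unchanged. The normal operator gives Theorem \ref{th2}, and integrality leads from there to Theorem \ref{th1}.

Let us describe the second step. To destroy the discs we make the boundary strictly pseudoconvex over a dense set of values of $z$. Each such perturbation has positive flux, so the complex leaves no longer close up around it. Their transverse coordinate is translated around the perturbation, and divided by $b$ around the annulus. When $b$ is an integer and the fluxes lie in a lattice, only $O(b^n)$ relevant holonomy maps occur in $n$ turns. One of them is therefore frequent, and the leaf through its fixed point satisfies \eqref{green} with $k=2$, however many perturbations have been made.

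The Aharonov--Bohm effect and a pigeonhole argument for fluxes were brought into the $\db$-Neumann problem by Christ and Fu \cite{CF}, in connection with compactness. Our count of holonomy maps resembles Garsia's count for Bernoulli convolutions \cite{Ga}. The final category argument, and the stability result in the Appendix, follow Boas \cite{Bo}.

Besides standard elliptic theory and basic properties of planar Brownian motion, we use three results on a smooth bounded pseudoconvex domain $\Omega$.
\begin{itemize}
\item[(H)] For a $\db$-closed $(0,1)$-form $\alpha\in L^2$, the equation $\db v=\alpha$ has a solution with $\|v\|\leq C\|\alpha\|$, where $C$ depends only on a bound for the diameter of $\Omega$ \cite{Ho}.
\item[(K)] If $\alpha$ is moreover smooth on $\oO$, there is a solution in $C^\infty(\oO)$ \cite{Ko}.
\item[(C)] The holomorphic functions in $C^\infty(\oO)$ are dense among those in $L^2(\Omega)$ \cite{Ca}.
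\end{itemize}

\section{The Levi-flat hypersurface of a flux}\label{sflux}

We write $z=e^\zeta$ and identify $\C^*\times\C$ with $X=(\C/2\pi i\Z)\times\C$. The function $E=e^{\gamma\im\zeta}=|e^{-i\gamma\zeta}|$ is multiplied by $b$ under $\zeta\mapsto\zeta+2\pi i$.

A \emph{flux} is a family $a=(a_p)_{p\in\Pi}$ of positive rational numbers, where $\Pi$ is a finite, possibly empty, subset of the strip $0<\im\zeta<2\pi$. The points of $\Pi+2\pi i\Z$ are its \emph{poles}. Set
\[\Phi(\zeta)=-\sum_{p\in\Pi}\frac{a_p}{2\pi}\int_\zeta^{\infty}\frac{e^{-i\gamma(\xi-p)}}{e^{\xi-p}-1}\,d\xi,\qquad W=we^{-i\gamma\zeta}+\Phi(\zeta).\]
The path of integration avoids the poles and ends with a horizontal ray pointing to the right. The period of $\Phi$ around $p+2\pi ij$ is $ia_pb^j$. Translating $\zeta$ and the path by $2\pi i$ multiplies $\Phi$ and $W$ by $b$. Hence
\[r=E^{-1}\re W=\re\big(we^{-i\gamma\re\zeta}\big)+\sum_{p\in\Pi} a_p\psi_p(\zeta)\]
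is well defined on $X$ away from the fibers over the poles. Here $E\psi_p$ is harmonic outside $p+2\pi i\Z$, and $E\psi_p-\frac1{2\pi}\log|\zeta-p|$ is harmonic near $p$.

The hypersurface $M=\{r=0\}$ has no points over the poles. It is foliated by the complex curves $W=it$, $t\in\R$. Every path in the $\zeta$-plane which avoids the poles lifts to the leaves. Over the real axis we integrate along that axis, and denote the points of $M$ by $(x,t)$, where $x=\zeta$ and $t=\im W$.

Let $\Lambda$ be a non-zero cyclic subgroup of $\mathbb{Q}$ containing every $a_p/b$. Over the strip $0\leq\im\zeta\leq2\pi$, integration inside the strip determines $\im W$ modulo $\Lambda$. We denote this class by $[t]\in\R/\Lambda$, and set
\[\Sigma=\{(\zeta,w)\in M:\ 0\leq\im\zeta<2\pi,\ [t]=0\}.\]

\begin{lemma}\label{lint}
\begin{enumerate}
\item $\Sigma$ is a locally closed complex curve. Its closure in $M$ is $\overline\Sigma=\Sigma\cup\{(x,t):t\in b^{-1}\Lambda\setminus\Lambda\}$.
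\item Let $c$ be a path in $\{\im\zeta>-2\pi\}$ from $x$ to $x'+2\pi in$, with $x,x'\in\R$ and $n\geq1$, which avoids the poles. Its lift from $(x,t)$ ends at $(x',h_c(t))$, where
\[h_c(t)=b^{-n}(t+\beta),\qquad\beta\in\Lambda.\]
\item If $t\notin b^{-1}\Lambda$, this lift does not meet $\overline\Sigma$.
\end{enumerate}
\end{lemma}
We call $h_c$ the \emph{holonomy} of $c$.
\begin{proof}
The coordinate $t$ extends over a thin strip around the real axis. There $\Sigma$ is given by $t\in\Lambda$ for $\im\zeta\geq0$, and by $t\in b^{-1}\Lambda$ for $\im\zeta<0$. Since $b$ is an integer, $\Lambda\subset b^{-1}\Lambda$, and (1) follows.

The periods of $\Phi$ in $\{\im\zeta>-2\pi\}$ lie in $i\Lambda$. Suppose that a point of $c$ lies in $2\pi j\leq\im\zeta\leq2\pi(j+1)$, so that $j\geq-1$. After translation by $-2\pi ij$, each determination of $\im W$ at the lifted point, computed inside the strip, has the form $b^{-j}(t+\beta)$ with $\beta\in\Lambda$. This gives (2). If such a number lies in $\Lambda$, then $t\in b^j\Lambda+\Lambda\subset b^{-1}\Lambda$. This gives (3).
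\end{proof}

\section{The Bergman projection near a complex curve}

We work in the setting of Theorem \ref{th2}. Replace $R$ by a relatively compact neighborhood $\{d<\delta\}$ of $\oS$, and define $\tR$ in the same way as $\tS$. Derivatives and $L^2$ norms on $\tR$ refer to the local coordinate $\zeta$. Set
\[W=\omega e^{-i\gamma\zeta},\qquad\varphi=\varepsilon E\chi(d),\qquad q=\varphi_{\zeta\bar\zeta}.\]
Then $\varphi\circ T=b\varphi$. Near $\oS$, the domain $\Omega$ coincides with the quotient $\cD$ of
\[\{(y,W)\in\tR\times\C:\ \re W+\varphi(y)<0\}\]
by $T(y,W)=(Ty,bW)$. We have $\chi'=\chi/s^2$ and $\chi''=(1-2s)\chi/s^4$. So for small $\delta$, the function $q$ is comparable to $\varphi/d^4$ where $d>0$, and
\begin{equation}\label{wall}
q>0\ \text{ where } d>0,\qquad|\varphi_\zeta|^2\leq C\varphi q.
\end{equation}

\subsection{The magnetic Laplacians}
For $\tau\in[1,2]$ let
\[D_\tau=\partial_\zeta-\tau\varphi_\zeta,\qquad D_\tau^*=-e^{-\tau\varphi}\partial_{\bar\zeta}\,e^{\tau\varphi},\qquad\Delta_\tau=D_\tau^*D_\tau.\]
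For $g\in C_c^\infty(\tR)$ we have $\|D_\tau g\|^2=\|D^*_\tau g\|^2+2\tau\|\sqrt q\,g\|^2$. The identity $\partial_\zeta|g|^2=\bar gD_\tau g-g\overline{D_\tau^*g}$ gives $|\nabla|g||\leq|D_\tau g|+|D_\tau^*g|$. The Dirichlet Poincar\'e inequality on $R$, applied to $(\sum_j|g\circ T^j|^2)^{1/2}$, gives $\|g\|\leq C\|\nabla|g|\|$. Thus
\begin{equation}\label{basic}
\|g\|+\|\nabla|g|\|+\|D_\tau^*g\|+\|\sqrt q\,g\|\leq C\|D_\tau g\|.
\end{equation}
Let $H_\tau$ be the completion of $C_c^\infty(\tR)$ for the norm $\|D_\tau g\|$. Then \eqref{basic} holds on $H_\tau$, and $\Delta_\tau$ is an isomorphism from $H_\tau$ to its dual. If $\mu$ is real, bounded and locally Lipschitz, with $|\nabla\mu|\leq C(1+\sqrt q)$, then $\mu H_\tau\subset H_\tau$ and
\begin{equation}\label{agmon}
\re\langle D_\tau g,D_\tau(\mu^2g)\rangle=\|D_\tau(\mu g)\|^2-\|\mu_\zeta g\|^2.
\end{equation}

Let $\cS$ be the Fr\'echet space of functions $F$ such that $(1+\varphi)^lF\in L^2(\tR)$ for all $l$.

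\begin{lemma}\label{lsmooth}
Let $F\in C_c^\infty(\tR)$ and $g_\tau=\Delta_\tau^{-1}F$. Then $g_\tau$ and $D_\tau g_\tau$ are smooth functions of $\tau$ with values in $\cS$. For $y$ in a compact subset of $\tR$ and $j\geq0$,
\begin{equation}\label{point}
|\partial_y^\alpha\partial_\tau^\nu(g_\tau\circ T^j)(y)|\leq C_{\alpha,\nu,l}\,b^{j(|\alpha|+1)}(1+b^j\varphi(y))^{-l}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\cH$ be the Fr\'echet space of those $g\in H_\tau$ for which $g$, $g_\zeta$ and $\sqrt q\,g$ belong to $\cS$. It does not depend on $\tau$. Indeed, by \eqref{wall} and \eqref{basic}, the norms $\|D_\tau\cdot\|$ are equivalent on functions supported in a given sublevel set of $\varphi$. Moreover, if $\kappa$ is a cut-off function equal to $1$ near $0$, then $\kappa(\varphi/n)g\to g$ in all these norms.

Let $\cH'$ be the space of distributions $F_0+\partial_{\bar\zeta}F_1+\sqrt q\,F_2$ with $F_0,F_1,F_2\in\cS$, with the quotient topology. By \eqref{wall}, $\Delta_\tau$ is a polynomial in $\tau$ whose coefficients map $\cH$ continuously to $\cH'$. Also, every $F'\in\cH'$ is a bounded functional on $H_\tau$.

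Put $g=\Delta_\tau^{-1}F'$ and take the Agmon weight $\mu=\min(A+\varphi,n)^l$. By \eqref{wall}, $|\mu_\zeta|^2\leq Cl^2A^{-1}\mu^2q$. Choosing $A$ large in terms of $l$, we get $\|\mu_\zeta g\|\leq\frac12\|D_\tau(\mu g)\|$. Then \eqref{agmon} yields
\[\|D_\tau(\mu g)\|\leq C_l\sum_{\nu=0}^2\|(1+\varphi)^{l+1}F_\nu\|,\]
uniformly in $n$ and $\tau$. Letting $n\to\infty$ shows that the maps $\Delta_\tau^{-1}:\cH'\to\cH$ are equicontinuous. Smoothness in $\tau$ now follows by iterating the identity $\Delta_\tau^{-1}-\Delta_{\tau'}^{-1}=\Delta_\tau^{-1}(\Delta_{\tau'}-\Delta_\tau)\Delta_{\tau'}^{-1}$.

For large $j$, rescale the disc of radius $b^{-j}$ around $T^jy$ to the unit disc. All derivatives of positive order of $\varphi$ become bounded uniformly in $j$. So $b^{-2j}\Delta_\tau$ becomes uniformly elliptic with uniformly smooth coefficients, and $1+\varphi$ is comparable to its value at the center. Interior estimates for $\Delta_\tau g_\tau=0$ and its $\tau$-derivatives give \eqref{point}. For bounded $j$, \eqref{point} is ordinary elliptic regularity.
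\end{proof}

\subsection{The normal operator}
Write $\vartheta=\im\zeta$, and let $m_j(u)$ be the $L^2$ norm of $u$ on $\{2\pi j\leq\vartheta<2\pi(j+1)\}$. We say that $u$ \emph{vanishes on $\partial\tS$} if $\kappa(\vartheta)u\in H^1_0(\tS)$ for all $\kappa\in C_c^\infty(\R)$.

We shall see that as $\vartheta\to+\infty$, the operator $4\Delta_\tau$ approaches the Dirichlet Laplacian $\Delta=-4\partial_\zeta\partial_{\bar\zeta}$ of $\tS$. The associated normal operator is
\[\cN(\lambda)=e^{-\lambda\vartheta}\Delta e^{\lambda\vartheta}:H^1_0(S)\to H^{-1}(S),\qquad\lambda\in\C.\]
This is the magnetic Laplacian on $S$ with closed complex potential $-i\lambda\,d\vartheta$.

\begin{lemma}\label{lliou}
For $s$ outside a discrete subset of $\R$, the only harmonic function $u$ on $\tS$ which vanishes on $\partial\tS$ and satisfies $\sup_{j\in\Z}b^{sj}m_j(u)<\infty$ is $u=0$.
\end{lemma}
\begin{proof}
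The family $\cN(\lambda)$ is holomorphic, Fredholm, and invertible at $0$. Since $d\vartheta$ has periods in $2\pi\Z$, the function $e^{i\vartheta}$ is defined on $S$ and conjugates $\cN(\lambda+i)$ to $\cN(\lambda)$. By the analytic Fredholm theorem, the real parts of the points of non-invertibility form a discrete set. Assume that $[s\gamma-\eta,s\gamma+\eta]$ avoids this set, with $\eta>0$.

For $F\in C_c^\infty(\tS)$ and $\sigma$ in this interval, put
\[v=\int_0^1e^{\lambda\vartheta}\cN(\lambda)^{-1}\Big(\sum_j(e^{-\lambda\vartheta}F)\circ T^j\Big)d\xi,\qquad\lambda=\sigma+i\xi.\]
Then $\Delta v=F$ and $v$ vanishes on $\partial\tS$. The integrand is holomorphic and $i$-periodic in $\lambda$, so $v$ does not depend on $\sigma$. Therefore
\[m_j(v)+m_j(\nabla v)\leq Cb^{sj}e^{-2\pi\eta|j|}.\]
Caccioppoli's inequality gives $m_j(\nabla u)\leq Cb^{-sj}$. We may thus integrate by parts, and we find $\int uF=\int\nabla u\cdot\nabla v=0$.
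\end{proof}

Fix a non-zero $F\geq0$ in $C_c^\infty(\tS)$ which is radial and supported in a small disc centered at $y_0$. Set $g_{\tau,n}=\Delta_\tau^{-1}(F\circ T^{-n})$.

\begin{p}\label{pslow}
Assume \eqref{green}. For every $\tau\in[1,2]$ there is $n\geq0$ such that $E^kD_\tau g_{\tau,n}\notin L^2(\tR)$.
\end{p}
\begin{proof}
Suppose the contrary, and write $g_n=g_{\tau,n}$. For $\eta>0$, the complex conjugate of $\exp(-ik\gamma\zeta+\eta\zeta^2)$ is bounded on $\tR$ and commutes with $D_\tau$, so it preserves $H_\tau$. Apply \eqref{basic} to its product with $g_n$, and let $\eta\to0$. We get $E^kg_n\in L^2$. Choose $s\in(0,k)$ as in Lemma \ref{lliou}, with $b^{-s}$ smaller than the left side of \eqref{green}. Then
\[A_n:=\sup_j b^{s(j-n)}m_j(g_n)<\infty.\]

We first describe the limits of translates. Let $u_n$ be a constant multiple of $g_n\circ T^{j_n}$, where $j_n\to+\infty$. It solves $D^*Du_n=F_n$, where $D=\partial_\zeta-\tau b^{j_n}\varphi_\zeta$ and $F_n$ is a multiple of a translate of $F$. Assume that for each $j$, the sequence $m_j(u_n)$ is bounded and $m_j(F_n-F_\infty)\to0$.

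For a compactly supported real $\kappa=\kappa(\vartheta)$, \eqref{agmon} shows that $\|D(\kappa u_n)\|$ is bounded. By \eqref{basic}, $|\kappa u_n|$ is bounded in $H^1_0(\tR)$, the function $\kappa u_n$ is bounded in $H^1(\tS)$, and $b^{j_n}\int q|\kappa u_n|^2$ is bounded. By Rellich's theorem and \eqref{wall}, a subsequence converges in every seminorm $m_j$ to a function $u$ which is zero outside $\tS$. Since $|\kappa u|\in H^1(\tR)$, the trace of $u$ on $\partial\tS$ is zero. So $u$ vanishes on $\partial\tS$, and $\Delta u=4F_\infty$ in $\tS$.

Suppose that $A_n$ is bounded along a subsequence. Take $u_n=g_n\circ T^n$, which is bounded in $L^2$ by \eqref{basic}. The limit $u$ lies in $L^2$, hence in $H^1_0(\tS)$ by Caccioppoli's inequality, and $\Delta u=4F$. Outside the small disc, $u$ is therefore a positive multiple of $G(y_0,\cdot)$. But $m_j(u)\leq Cb^{-sj}$, so the mean value property gives $G(y_0,T^jy_0)\leq Cb^{-sj}$ for large $j$. This contradicts the choice of $s$.

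Thus $A_n\to\infty$. Choose $j_n$ with $b^{s(j_n-n)}m_{j_n}(g_n)\geq A_n/2$. Since $\|g_n\|$ is bounded, $j_n-n\to+\infty$. Take $u_n=g_n\circ T^{j_n}/m_{j_n}(g_n)$. Now $F_\infty=0$, and the limit satisfies $m_0(u)=1$ and $m_j(u)\leq2b^{-sj}$ for all $j$. This contradicts Lemma \ref{lliou}.
\end{proof}

\subsection{Proof of Theorem \ref{th2}}
By Proposition \ref{pslow}, there is one $n$ such that $g_\tau:=g_{\tau,n}$ satisfies $E^kD_\tau g_\tau\notin L^2$ for a set of $\tau$ of positive measure. Choose a real $\phi\in C_c^\infty((1,2))$ which is non-zero on a part of this set of positive measure. Define
\[\tilde H(y,W)=\int\phi(\tau)e^{\tau(W+\varphi)}D_\tau g_\tau\,d\tau,\qquad\tilde V(y,t)=\int\phi(\tau)e^{i\tau t}g_\tau\,d\tau.\]
The function $\tilde H$ is holomorphic wherever $\Delta_\tau g_\tau=0$, hence for $y$ outside a compact set. We regard $\tilde V$ as a function on the boundary $W=-\varphi+it$. There
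\begin{equation}\label{HLV}
\tilde H=L\tilde V,\qquad L=\partial_\zeta+i\varphi_\zeta\partial_t.
\end{equation}
The field $L$ is characterized by $L\zeta=1$ and $L\bar\zeta=L\overline W=0$, so it descends to $\partial\cD$. Let $\kappa(\vartheta)$ be a smooth cut-off function, zero for $\vartheta\leq0$ and one for $\vartheta\geq1$. Put
\[H=\sum_j(\kappa\tilde H)\circ T^j,\qquad V=\sum_j(\kappa\tilde V)\circ T^j.\]

\emph{The singularity of $H$.} Let $y$ range over a compact subset of $\tR$. By \eqref{point} and integration by parts in $\tau$, the derivatives of order $\nu$ of the $j$-th terms of these series are bounded by
\begin{equation}\label{terms}
C_{\nu,l}\,b^{j(\nu+2)}(1+b^j\varphi)^{-l}(1+b^j|W+\varphi|)^{-l}
\end{equation}
for every $l$. So both series converge in $C^\infty$, up to the boundary, away from $\oS=\{\varphi=W=0\}$.

The $j$-th term of $H$ has frequencies in $(b^j,2b^j)$, and these intervals are disjoint. For $\nu\geq0$, Plancherel's theorem on the half-plane $\re W<-\varphi(y)$ gives
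\begin{equation}\label{planch}
\int|\partial_W^{\nu+1}H|^2=\pi\sum_jb^{2j\nu}\int\phi(\tau)^2\tau^{2\nu+1}|\kappa D_\tau g_\tau|^2(T^jy)\,d\tau.
\end{equation}

We identify a function $f$ on $\Omega$ with the form $f\,dz\wedge dw$. Let $\theta$ be a cut-off function equal to $1$ near $\oS$ and supported where $\Omega$ coincides with $\cD$. Set
\[f_0=\partial(\theta H\,d\zeta).\]
By \eqref{planch} with $\nu=0$, we have $f_0\in L^2(\Omega)$. Locally only finitely many terms of $H$ fail to be holomorphic, so $\db f_0$ is smooth on $\oO$.

We claim that $f_0\notin W^k(\Omega)$. Otherwise $\partial_W^{k+1}H$ is square integrable near $\oS$. By \eqref{terms} it is then square integrable on the whole fibers over compact subsets of $\tR$. So \eqref{planch} shows that for almost every $\tau$ with $\phi(\tau)\neq0$, the function $E^kD_\tau g_\tau$ is square integrable on $\{d\leq\delta/2,\ \vartheta\geq1\}$. On the rest of $\tR$ we have $E\leq C(1+\varphi)$, and Lemma \ref{lsmooth} applies. Thus $E^kD_\tau g_\tau\in L^2(\tR)$ for these $\tau$, contrary to the choice of $\phi$.

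\emph{The projection of $f_0$.} Define smooth functions $H_J,V_J$ like $H,V$, with $\kappa$ replaced by $\kappa_J(\vartheta)=\kappa(\vartheta)-\kappa(\vartheta-2\pi J)$. By \eqref{terms} and Plancherel's theorem, $\partial(\theta H_Jd\zeta)\to f_0$ in $L^2$ as $J\to\infty$. Let $h$ be a holomorphic $(2,0)$-form smooth on $\oO$. On the boundary, $d(\theta V_J)\wedge\bar h=L(\theta V_J)\,d\zeta\wedge\bar h$. Stokes' theorem, applied on $\Omega$ and on $\partial\Omega$, gives
\[\int_\Omega\partial(\theta H_Jd\zeta)\wedge\bar h=\int_{\partial\Omega}\big(\theta H_J-L(\theta V_J)\big)d\zeta\wedge\bar h.\]
By \eqref{HLV},
\[\theta H_J-L(\theta V_J)=-(L\theta)V_J-\theta\sum_j\big((\kappa_J)_\zeta\tilde V\big)\circ T^j.\]
The first term converges in $C^\infty$, since $L\theta=0$ near $\oS$. In the second term, the contribution of $\kappa(\vartheta)$ is smooth and independent of $J$. That of $\kappa(\vartheta-2\pi J)$ has $L^2$ norm $O(b^{-J/2})$, because $\tilde V\in L^2(\tR\times\R)$ and $T$ dilates $t$ by $b$.

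So the boundary densities converge in $L^2$ to a smooth function $e$. Extend $e$ smoothly to $\oO$, with support where $\Omega$ coincides with $\cD$, and set $f_1=\partial(e\,d\zeta)$. Then $\int_\Omega f_0\wedge\bar h=\int_\Omega f_1\wedge\bar h$. By (C), $Pf_0=Pf_1$.

Finally, (K) gives $v\in C^\infty(\oO)$ with $\db v=\db f_0$. Then $f_1-v$ is smooth on $\oO$, and
\[P(f_1-v)=P(f_0-v)=f_0-v\notin W^k(\Omega).\]
This proves Theorem \ref{th2}.\qed

\section{Perturbations of the boundary}

We return to the notation of Section \ref{sflux}. As in \cite{DF}, pseudoconvexity will be checked after multiplying the defining function by a local branch of $E$.

\begin{defi}
A smooth function $\sigma\geq0$ on an open subset of $X$ is \emph{admissible} if
\begin{itemize}
\item $E\sigma$ is plurisubharmonic;
\item where $\sigma>0$, the complex Hessian of $E\sigma$ is positive on every vector with $d\zeta\neq0$;
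\item some continuous plurisubharmonic function $v\geq0$ has the same zero set as $\sigma$.
\end{itemize}
\end{defi}

Sums of admissible functions are admissible. For a function $\psi\geq0$ with $\psi''>0$, the Cauchy--Schwarz inequality gives
\[E^{-1}i\partial\db\big(E\psi(u)\big)\geq\psi'(u)\,i\partial\db u-\frac{\psi'(u)^2}{\psi''(u)}\,\frac{\gamma^2}{4}\,i\,d\zeta\wedge d\bar\zeta.\]
For $\psi(u)=\chi(u/A)$ and $0<u<A/2$ we have $\psi'/\psi''=u^2/(A-2u)$. Hence, if $u$ is strictly plurisubharmonic near a compact set and $A$ is large, then $\chi(u/A)$ is admissible near that set, with $v=\max(u,0)$. Moreover $E\chi(u/A)$ is strictly plurisubharmonic there wherever $u>0$.

\subsection{The initial domain}
Let $u_0=(\re\zeta)^2+|w|^2-9$ and $X_0=\{u_0\leq1\}$. On $X_0$ set
\[\rho_0=\re\big(we^{-i\gamma\re\zeta}\big)+A'\chi(u_0/A).\]
Here $A>2$ is large as above, and $A'$ is so large that $\rho_0>0$ on $\partial X_0$. The function $\rho_0$ is convex in the variables $(\re\zeta,we^{-i\gamma\re\zeta})$, independent of $\im\zeta$, and somewhere negative. So $\{\rho_0<0\}$ is a smooth bounded domain. It is pseudoconvex, and strictly so where $u_0>0$. Where $u_0\leq0$ we have $\partial_w\rho_0\neq0$.

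We can therefore fix $\eta_0>0$ with the following property. If $\rho\in C^\infty(X_0)$ and $\|\rho-\rho_0\|_{C^2}\leq\eta_0$, then $\Omega_\rho=\{\rho<0\}$ is a smooth domain whose closure misses $\partial X_0$, and
\begin{equation}\label{nonvert}
\partial_w\rho\neq0\ \text{ on }K_\rho.
\end{equation}
Here $K_\rho$ is the compact set of boundary points which are not strictly pseudoconvex. Let $\cP$ be the set of such $\rho$ for which $\Omega_\rho$ is pseudoconvex. It is closed in $C^\infty(X_0)$.

\begin{defi}
A \emph{configuration} consists of a function $\rho\in\cP$ with $\|\rho-\rho_0\|_{C^2}<\eta_0$ and a flux $a$, such that $K_\rho\subset M$ and $\rho-r$ is admissible near $K_\rho$. We write $U_\rho$ for the interior of $\{\rho=r\}$ in $X$.
\end{defi}

The function $\rho_0$ with the empty flux is a configuration, and $U_{\rho_0}=\{u_0<0\}$. In every configuration the boundary is strictly pseudoconvex over the poles, because $M$ has no points there.

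\subsection{Adding an admissible function or a pole}

\begin{lemma}\label{ladd}
Let $(\rho,a)$ be a configuration.
\begin{enumerate}
\item Let $\sigma\in C^\infty(X_0)$ be admissible near $K_\rho$. For small $\varepsilon>0$, $(\rho+\varepsilon\sigma,a)$ is a configuration, and $K_{\rho+\varepsilon\sigma}\subset K_\rho\cap\{\sigma=0\}$.
\item Fix finitely many new poles and a small $\delta>0$. Every flux $a'$ which extends $a$ by sufficiently small values at these poles belongs to a configuration $(\rho',a')$. The set $U_{\rho'}$ contains the points of $U_\rho$ at which $\zeta$ has distance more than $\delta$ from the new poles. Moreover $\rho'\to\rho$ in $C^\infty$ as the new values tend to zero.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $\rho'=\rho+\varepsilon\sigma$. For small $\varepsilon$, the set $K_{\rho'}$ lies in a neighborhood of $K_\rho$ where $\rho-r$ and $\sigma$ are admissible. There $E\rho'$ is plurisubharmonic, since $Er$ is pluriharmonic. So $\Omega_{\rho'}$ is pseudoconvex. At a point of $K_{\rho'}$ the complex tangent has $d\zeta\neq0$, by \eqref{nonvert}. Admissibility then forces $\rho-r=\sigma=0$ there, so the point lies in $M$. At this point $\rho=0$ and $d\rho=d\rho'$, and the Levi form of $\rho$ is at most that of $\rho'$. Hence it lies in $K_\rho$.

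(2) For each new $p$, modify $E\psi_p$ in the disc $|\zeta-p|<\delta$, replacing $\log|\zeta-p|$ by a larger smooth radial function. We choose this function strictly subharmonic in the open disc, and equal to the logarithm to infinite order on its boundary. We obtain a smooth function $\psi_p^\delta$ on $\C/2\pi i\Z$. Set $\rho'=\rho+\sum a'_p\psi_p^\delta$, summing over the new poles.

As in (1), $\Omega_{\rho'}$ is pseudoconvex, and $K_{\rho'}$ lies in $\{\rho=r\}$ and avoids the open discs. For the function $r'$ of the new flux we have
\[\rho'-r'=(\rho-r)+\sum a_p'(\psi_p^\delta-\psi_p).\]
This vanishes on $K_{\rho'}$, so $r'=0$ there. Away from $p$, the function $\psi_p^\delta-\psi_p$ is admissible, with $v=\max(0,\log(\delta/|\zeta-p|))$ near the disc and $v=0$ elsewhere. All the assertions follow.
\end{proof}

\subsection{Removing weakly pseudoconvex points}

\begin{lemma}\label{lcut}
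Let $(\rho,a)$ be a configuration, and let $Y\subset M$ and $Z\subset K_\rho$ be compact. Assume that every point of $Z$ can be joined to $M\setminus K_\rho$ by a path in its leaf which avoids $Y$. Then there is $\sigma\in C^\infty(X_0)$ which is admissible near $K_\rho$, zero near $Y$, and positive on $Z$.
\end{lemma}
\begin{proof}
Join $x_1\in Z$ to $x_2\notin K_\rho$ by a simple arc of this kind. Thicken the arc to a smoothly bounded disc $D$ in the leaf, with closure disjoint from $Y$. The map
\[(x,t)\mapsto\big(\zeta(x),\,w(x)+ite^{i\gamma\zeta(x)}\big),\qquad x\in D,\ |t|<\eta,\]
is a foliated chart of $M\setminus Y$ for small $\eta$. We may assume that $\overline{D'}\times[-\eta,\eta]$ misses $K_\rho$ for a small disc $D'$ around $x_2$.

Compose the Green function of $D$ with pole $x_2$ with a smooth increasing convex function vanishing near $0$, and modify the result in $D'$. We get $g\in C^\infty_c(D)$ which is non-negative, subharmonic outside $D'$, and positive at $x_1$. Multiply $g$ by a non-negative cut-off function of $t$ and extend by zero. A finite sum of such products is a function $f\in C_c^\infty(M)$ which is subharmonic along the leaves near $K_\rho$, with $f=0$ on $Y$ and $f\geq2$ on $Z$.

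Extend $f$ smoothly to $X$, and set $u=f+\varepsilon u_0+A_1r^2-1$. For small $\varepsilon>0$ we have $u<0$ on $Y$ and $u>0$ on $Z$. On $K_\rho$, the complex Hessian of $f+\varepsilon u_0$ is positive on $\ker\partial r$, and that of $r^2$ is $2|\partial r|^2$. So $u$ is strictly plurisubharmonic near $K_\rho$ for large $A_1$. Take $\chi(u/A)$ with $A$ large, multiplied by a cut-off function which equals $1$ near $K_\rho$ and vanishes near the fibers over the poles.
\end{proof}

\section{Recurrence of the leaves}

\begin{defi}
Fix a flux, an open set $U\subset X$, a compact interval $I$ and an integer $m\geq1$. A path $c$ from $[-1,1]$ to $(-1,1)+2\pi im$ is \emph{$(U,I,m)$-good} if
\begin{itemize}
\item it avoids the poles, and $-2\pi<\im c<2\pi m$ except at its end;
\item its lifts from $(c(0),t)$, $t\in I$, stay in $U$;
\item $h_c(I)$ lies in the interior of $I$.
\end{itemize}
Let $B$ be planar Brownian motion from $0$, stopped when $\im B$ first equals $2\pi m$. We call $U$ \emph{recurrent} if for some $I$ and $m$,
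\begin{equation}\label{rec}
\Pr\big(x+B\text{ is $(U,I,m)$-good}\big)>b^{-m}\qquad\text{for all }x\in[-1,1].
\end{equation}
A configuration is recurrent if $U_\rho$ is.
\end{defi}

For a fixed sample path, goodness is an open condition on $x$. By Fatou's lemma the probability in \eqref{rec} is lower semicontinuous, so it has a minimum $\mu>b^{-m}$. Note also that \eqref{rec} implies $[-1,1]\times I\subset U$. Concatenations of good paths, suitably translated, are good. By the strong Markov property, $(U,I,\ell m)$-good paths have probability at least $\mu^\ell$.

We now choose $b$. Let $\mu_0>0$ be the minimum over $x\in[-1,1]$ of the probability that Brownian motion from $x$ leaves the rectangle $|\re\zeta|<2$, $|\im\zeta|<2\pi$ through $(-1,1)+2\pi i$. This is an absolute constant, and \emph{we fix an integer $b>1/\mu_0$}.

The initial configuration is then recurrent, with $m=1$ and $I=[-1/b,1/b]$. Indeed, along the lifts of these paths $|w|=|t|/E\leq1$, so $u_0<0$, and their holonomy is $t\mapsto t/b$.

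\begin{lemma}\label{lopen}
Let $U$ be recurrent for the flux $a$. Let $a^\nu$ be fluxes on a fixed set $\Pi'\supset\Pi$ which converge to $a$, extended by zero. Let $U_\nu$ be open sets which eventually contain each compact subset of $U$ missing the fibers over $\Pi'$. Then $U_\nu$ is recurrent for $a^\nu$ when $\nu$ is large, with the same $I$ and $m$.
\end{lemma}
\begin{proof}
Otherwise \eqref{rec} fails at points $x_\nu$, and we may assume $x_\nu\to x$. Almost surely $x+B$ misses $\Pi'+2\pi i\Z$. If it is also good, then $x_\nu+B$ is good for $U_\nu$ and $a^\nu$ when $\nu$ is large, since the lifts converge uniformly. Fatou's lemma gives a contradiction.
\end{proof}

\subsection{A leaf with slowly decaying Green function}

\begin{p}\label{pleaf}
Let $(\rho,a)$ be a recurrent configuration. For a suitable $\Lambda$, there is a smoothly bounded domain $S\Subset\Sigma\cap U_\rho$ which satisfies \eqref{green} with $k=2$, and such that no component of $\Sigma\setminus\oS$ is contained in $K_\rho$.
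\end{p}
\begin{proof}
Write $U=U_\rho$ and $n=\ell m$. By Lemma \ref{lint}, the holonomy of a $(U,I,n)$-good path is $t\mapsto b^{-n}(t+\beta)$, with $\beta$ in a lattice independent of $\ell$. Since it maps $I$ into $I$, there are at most $Cb^n$ possibilities for $\beta$. For the starting point $0$, one of them occurs with probability at least $\mu^\ell/(Cb^n)$. Its fixed point $t_*=\beta/(b^n-1)$ is rational and lies in $I$.

Let $\cL$ be the leaf of $M\cap U$ through $(0,t_*)$, and let $\tilde\cL$ be its covering on which $\zeta$ is defined. Put $J=[-1,1]\times\{t_*\}\subset\tilde\cL$ and $y_0=(0,t_*)$. Consider the probability that Brownian motion on $\tilde\cL$ from $y$ survives until $\im\zeta$ first equals $2\pi n$, and is then in $T^nJ$. This is a non-negative harmonic function of $y$ on $\{\im\zeta<2\pi n\}$. At $y_0$ it is at least $\mu^\ell/(Cb^n)$.

Since $[-1,1]\times I$ is compact in $U$, the Harnack constant on $J$ is bounded independently of $\ell$ and $t_*$. As $\mu>b^{-m}$, we can fix $\ell$ so large that the probability exceeds $b^{-2n}$ on $J$. By Dini's theorem, the same holds with $\cL$ replaced by a large smoothly bounded domain $S_0\Subset\cL$. Let $\mu_1>b^{-2n}$ be the resulting minimum on $J$.

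The Green function of $\tS_0$ with pole $T^{jn}y_0$ is non-negative and superharmonic. On $T^{jn}J$ it has a positive lower bound $c_1$ independent of $j$. Applying optional stopping $j$ times gives
\[G(y_0,T^{jn}y_0)\geq c_1\mu_1^j.\]
Thus \eqref{green} holds with $k=2$ for $S_0$, and for every larger domain.

All determinations of $\im W$ on $\cL$ are rational, and $\overline{S_0}$ is covered by finitely many plaques. So we can choose $\Lambda$ such that $\overline{S_0}\subset\Sigma$.

Let $D$ be a component of $\Sigma\setminus\overline{S_0}$ contained in $K_\rho$. Suppose that $D$ accumulates at a point $(x,t_1)$ of $\overline\Sigma\setminus\Sigma$. For small $\eta$, the plaque $\{-\eta<\im\zeta<0,\ t=t_1\}$ lies in $\Sigma\setminus\overline{S_0}$ and meets $D$. It is connected and unbounded, which is impossible. Therefore $D\Subset\Sigma$ and $\partial D\subset\partial S_0\subset U$.

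Near $K_\rho$ there is a plurisubharmonic function $v\geq0$ with the same zero set as $\rho-r$. It vanishes near $\partial D$. By the maximum principle on the small translates of $D$ in the $w$ direction, it vanishes near $\overline D$. Thus $\overline D\subset U$. There are finitely many such components, and we let $S$ be the interior in $\Sigma$ of their union with $\overline{S_0}$.
\end{proof}

\subsection{Recurrence away from the leaf}

\begin{p}\label{pavoid}
Assume \eqref{rec}, and assume that two $(U,I,m)$-good paths have different holonomies. Then for every $\Lambda$ as in Section \ref{sflux}, the set $(U\cap M)\setminus\overline\Sigma$ contains a compact set $Q$ all of whose open neighborhoods in $X$ are recurrent.
\end{p}
\begin{proof}
The two holonomies $h_0,h_1$ have the same slope, so their fixed points $t_0,t_1$ differ. The points $h_1^j(t_0)$ are distinct and lie in $I$, so one of them is not in $b^{-1}\Lambda$. For this $j$ and large $l$, the map $h_*=h_1^jh_0^l$ sends $I$ into the interior of a compact interval $I'\subset I$ disjoint from $b^{-1}\Lambda$.

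Put $m_*=(j+l)m$. Joining copies of the two paths by segments of $[-1,1]$ and its translates, we get from each $x\in[-1,1]$ a $(U,I,m_*)$-good path with holonomy $h_*$. Prolong it by a short upward segment. Brownian motion follows the prolonged path arbitrarily closely with positive probability, and the stopped path is then good with holonomy $h_*$. By lower semicontinuity, the probability of this last event has a lower bound $c_2>0$ independent of $x$.

Consider $\ell$ successive $(U,I,m)$-good paths followed by one of this kind. By Lemma \ref{lint}(3), the lifts of the concatenation which start with $t\in I'$ avoid $\overline\Sigma$. It is therefore $(U',I',\ell m+m_*)$-good, where $U'$ is $U$ with $\overline\Sigma$ and the fibers over the poles removed. Its probability is at least $c_2\mu^\ell$, which exceeds $b^{-\ell m-m_*}$ for large $\ell$. So $U'$ is recurrent. By Lemma \ref{lopen}, some open $U''\Subset U'$ is recurrent. Take $Q=\overline{U''}\cap M$.
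\end{proof}

\section{Proof of Theorem \ref{th1}}

\begin{p}\label{pstep}
Let $(\rho,a)$ be a recurrent configuration, and let $0<\im p<2\pi$. There are recurrent configurations $(\rho',a')$, with $\rho'$ arbitrarily close to $\rho$ in $C^\infty$, such that $p$ is a pole of $a'$ and $\Omega_{\rho'}$ satisfies the hypotheses of Theorem \ref{th2} with $k=2$.
\end{p}
\begin{proof}
\emph{Adding poles.} Let $I,m$ be as in \eqref{rec}. Choose a small circle $c_0$ through $0$ whose closed disc misses the poles and $p+2\pi i\Z$. We take it so small that the plaques $t\in I$ over this disc lie in $U_\rho$. Pick $p'$ inside the circle with $\im p'>0$. Then pick a good path $c$ from $0$ which misses $\{p,p'\}+2\pi i\Z$.

By Lemma \ref{ladd}(2), we add the pole $p'$, and also $p$ if it is not already a pole. Take $\delta$ small, and then the new values of the flux small. By Lemma \ref{lopen} the configuration remains recurrent, with the same $I$ and $m$. Both $c$ and the concatenation of $c_0$ with $c$ are good, and their holonomies differ by $\pm b^{-m}a_{p'}\neq0$. We denote the new configuration again by $(\rho,a)$.

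Let $\Lambda$ and $S$ be given by Proposition \ref{pleaf}, and $Q$ by Proposition \ref{pavoid}. Put $Y=\oS\cup Q$, a compact subset of $U_\rho\cap M$.

\emph{Isolating $S$.} Let $d$ be a defining function of $S$ in $\Sigma$. In the coordinates $(x,\omega)$ of \eqref{model} we have $r=\re(\omega e^{-i\gamma\log|z|})$. For small $\delta_1$, the tube $O=\{d<\delta_1,\ |\omega|<\delta_1\}$ is embedded and its closure misses $Q$. We check that $Z=\partial O\cap K_\rho$ satisfies the hypothesis of Lemma \ref{lcut}.

A point of $Z$ with $\omega=0$ lies in $\Sigma\setminus\oS$. Its component in this set misses $Y$ and is not contained in $K_\rho$, so the required path exists.

At a point of $Z$ with $\omega\neq0$, represented with $0\leq\im\zeta<2\pi$, the class $[t]$ is that of a real number of modulus $E|\omega|\in(0,b\delta_1]$. On $Q$ the class $[t]$ stays away from $0$, since $Q$ is compact and misses $\overline\Sigma$. So for small $\delta_1$, our value of $[t]$ is taken neither on $\Sigma$ nor on $Q$. Now lift a path in $0\leq\im\zeta<2\pi$ which avoids the poles and reaches large values of $\re\zeta$. The class $[t]$ is constant along the lift, so the lift avoids $Y$, and it ends outside $K_\rho$.

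Lemmas \ref{lcut} and \ref{ladd}(1) give a configuration $(\rho_1,a)$, arbitrarily close to $(\rho,a)$, with $Y\subset U_{\rho_1}$ and $K_{\rho_1}\cap\partial O=\emptyset$.

\emph{Inserting the model.} Choose $\theta\in C^\infty_c(O)$ equal to $1$ near the compact set $\oS\cup(K_{\rho_1}\cap O)$. For small $\delta_1$, both $\chi(d)$ and $E\chi(d)$ are strictly subharmonic where $0<d<\delta_1$, as in \eqref{wall}. Hence $\theta\chi(d)$ is admissible near $K_{\rho_1}$. For small $\varepsilon>0$, Lemma \ref{ladd}(1) shows that $\rho'=\rho_1+\varepsilon\theta\chi(d)$ defines a configuration. It is recurrent because $Q\subset U_{\rho'}$. Near $\oS$, the domain $\Omega_{\rho'}$ is given by \eqref{model}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $\mathcal X\subset\cP$ be the closure of the set of functions $\rho$ which occur in recurrent configurations. It is a non-empty complete metric space. Write $P_\rho$ for the Bergman projection of $\Omega_\rho$. For $\nu\geq1$, and for $p$ in a countable dense subset of the strip $0<\im\zeta<2\pi$, set
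\begin{align*}
\mathcal A_\nu&=\{\rho\in\mathcal X:\ \|P_\rho f\|_{W^2(\Omega_\rho)}>\nu\|f\|_{C^\nu(X_0)}\text{ for some }f\in C^\infty(X_0)\},\\
\mathcal B_p&=\{\rho\in\mathcal X:\ K_\rho\text{ has no point with }\zeta=p\}.
\end{align*}
The Sobolev norm is allowed to be infinite. The sets $\mathcal B_p$ are open, and so are the sets $\mathcal A_\nu$, by Proposition \ref{pstab}. By Proposition \ref{pstep} and Theorem \ref{th2}, all of them are dense. Baire's theorem gives a function $\rho$ in their intersection. Set $\Omega=\Omega_\rho$.

If $P_\rho$ mapped $C^\infty(X_0)$ into $W^2(\Omega)$, it would do so continuously, by the closed graph theorem. Then $\rho\notin\mathcal A_\nu$ for large $\nu$, a contradiction.

Suppose that $\partial\Omega$ contains an analytic disc. After shrinking we may assume that it is embedded, and it then lies in $K_\rho$. By \eqref{nonvert}, $\zeta$ is not constant on it. Its projection to the $\zeta$-cylinder is therefore open and contains one of the points $p$. This contradicts $\rho\in\mathcal B_p$.
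\end{proof}

\appendix
\section{On the stability of the Bergman projection}

The following is a version of the stability theorem in \cite{Bo}. We include the short proof.

\begin{p}\label{pstab}
Let $\rho_j\to\rho$ in $\cP$, and let $f\in C^\infty(X_0)$. Then $P_{\rho_j}f\to P_\rho f$ locally uniformly on $\Omega_\rho$, with all derivatives. In particular, $\|P_\rho f\|_{W^2(\Omega_\rho)}$ is lower semicontinuous in $\rho$.
\end{p}
\begin{proof}
Extended by zero, the functions $P_{\rho_j}f$ are bounded in $L^2(X_0)$. Any weak limit $F$ is holomorphic on $\Omega_\rho$ and vanishes outside it. Let $h\in C^\infty(X_0)$ be holomorphic on $\Omega_\rho$. Then $\|\db h\|_{L^2(\Omega_{\rho_j})}\to0$. By (H), there are holomorphic functions $h_j$ on $\Omega_{\rho_j}$ with $\|h_j-h\|_{L^2(\Omega_{\rho_j})}\to0$. Since $f-P_{\rho_j}f$ is orthogonal to $h_j$ on $\Omega_{\rho_j}$, the limit $f-F$ is orthogonal to $h$ on $\Omega_\rho$. By (C), $F=P_\rho f$. Finally, for holomorphic functions weak $L^2$ convergence implies locally uniform convergence of all derivatives.
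\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba1} D.~E.~Barrett, {\sl Behavior of the Bergman projection on the Diederich--Forn{\ae}ss worm,} Acta Math. {\bf 168} (1992), 1--10.

\bibitem{Ba2} D.~E.~Barrett, {\sl The Bergman projection on sectorial domains,} Contemp. Math. {\bf 212} (1998), 1--24.

\bibitem{Bo} H.~P.~Boas, {\sl The Lu Qi-Keng conjecture fails generically,} Proc. Amer. Math. Soc. {\bf 124} (1996), 2021--2027.

\bibitem{BS} H.~P.~Boas and E.~J.~Straube, {\sl De Rham cohomology of manifolds containing the points of infinite type, and Sobolev estimates for the $\db$-Neumann problem,} J. Geom. Anal. {\bf 3} (1993), 225--235.

\bibitem{Ca} D.~Catlin, {\sl Boundary behavior of holomorphic functions on pseudoconvex domains,} J. Differential Geom. {\bf 15} (1980), 605--625.

\bibitem{Ch} M.~Christ, {\sl Global $C^\infty$ irregularity of the $\db$-Neumann problem for worm domains,} J. Amer. Math. Soc. {\bf 9} (1996), 1171--1185.

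\bibitem{CF} M.~Christ and S.~Fu, {\sl Compactness in the $\db$-Neumann problem, magnetic Schr\"odinger operators, and the Aharonov--Bohm effect,} Adv. Math. {\bf 197} (2005), 1--40.

\bibitem{DF} K.~Diederich and J.~E.~Forn{\ae}ss, {\sl Pseudoconvex domains: an example with nontrivial Nebenh\"ulle,} Math. Ann. {\bf 225} (1977), 275--292.

\bibitem{Ga} A.~M.~Garsia, {\sl Arithmetic properties of Bernoulli convolutions,} Trans. Amer. Math. Soc. {\bf 102} (1962), 409--432.

\bibitem{GM} S.~Gol\'enia and S.~Moroianu, {\sl The spectrum of magnetic Schr\"odinger operators and $k$-form Laplacians on conformally cusp manifolds,} arXiv preprint, July 2005.

\bibitem{Ho} L.~H\"ormander, {\sl $L^2$ estimates and existence theorems for the $\db$ operator,} Acta Math. {\bf 113} (1965), 89--152.

\bibitem{Ki} C.~O.~Kiselman, {\sl A study of the Bergman projection in certain Hartogs domains,} Proc. Sympos. Pure Math. {\bf 52}, Part 3 (1991), 219--231.

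\bibitem{Ko} J.~J.~Kohn, {\sl Methods of partial differential equations in complex analysis,} Proc. Sympos. Pure Math. {\bf 30}, Part 1 (1977), 215--237.

\bibitem{KN} J.~J.~Kohn and L.~Nirenberg, {\sl Non-coercive boundary value problems,} Comm. Pure Appl. Math. {\bf 18} (1965), 443--492.

\bibitem{Ma} P.~Matheos, {\sl A Hartogs domain with no analytic discs in the boundary for which the $\db$-Neumann problem is not compact,} preprint, 1997; see \cite[Theorem 2.5]{St}.

\bibitem{St} E.~J.~Straube, {\sl Aspects of the $L^2$-Sobolev theory of the $\db$-Neumann problem,} Proceedings of the ICM (Madrid, 2006), Vol.~II; numbering as in arXiv:math/0601128.

\bibitem{WYZ} Q.~Wang, Y.~Yuan and X.~Zhang, {\sl Analytic discs and compactness of the $\db$-Neumann operator,} preprint arXiv:2609.01561.

\end{thebibliography}
\end{document}
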